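# Two-sided capacity bounds for hitting probabilities without commuting filtrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dalang and Nualart proved that the hitting probabilities of a two-parameter nonlinear hyperbolic SPDE are comparable to $\operatorname{Cap}_{d-4}$ when the diffusion coefficient is smooth and there is no drift. We prove the sharp two-sided bound for any number of parameters, Hölder continuous diffusion coefficients and arbitrary bounded drift. The proof uses neither a commuting filtration nor Malliavin calculus. It also gives two-sided capacity bounds, and hence a complete description of the compact polar sets, for nonlinear systems of stochastic heat equations, fractional Brownian motion and the fractional Brownian sheet.

## 1. Introduction

For $\beta<d$ and $z\in\mathbb R^d$, let $\kappa_\beta(z)=|z|^{-\beta}$ if $\beta>0$, let $\kappa_0(z)=1+\log^+(1/|z|)$, and let $\kappa_\beta=1$ if $\beta<0$. For compact $A\subset\mathbb R^d$, set
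$$\operatorname{Cap}_\beta(A)=\Big(\inf_\nu\iint\kappa_\beta(x-y)\,\nu(dx)\nu(dy)\Big)^{-1},$$
where $\nu$ ranges over probability measures on $A$. A *box* is a product of compact intervals of positive length. We say that a continuous $\mathbb R^d$-valued field $X$ satisfies $(\mathrm H_\beta)$ on a box $I$ if, for every $M$, there are $c,C\in(0,\infty)$ such that
$$c\operatorname{Cap}_\beta(A)\le \mathbb P\{X(I)\cap A\ne\emptyset\}\le C\operatorname{Cap}_\beta(A)\quad\text{for all compact }A\subset\{|x|\le M\}.$$

### Previously known results

**Hyperbolic equations.** Khoshnevisan and Shi [KS] proved $(\mathrm H_{d-2N})$ for the $N$-parameter Brownian sheet. Dalang and Nualart [DN, Theorem 5.1] proved $(\mathrm H_{d-4})$ for the system $\partial_1\partial_2X=\sigma(X)\dot W$, with $\sigma\in C_b^\infty$ uniformly elliptic. With a bounded drift, their lower and upper bounds are $c_\varepsilon\operatorname{Cap}_{d-4}(A)^{1+\varepsilon}$ and $C_\varepsilon\operatorname{Cap}_{d-4}(A)^{1/(1+\varepsilon)}$ [DN, Corollary 5.3]. These upper bounds rest on Cairoli's inequality, which needs a commuting filtration. For that reason [DN] obtains only a lower bound for the fractional Brownian sheet.

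**Gaussian fields.** For fractional Brownian motions and sheets, and for the linear heat equation, the known bounds have the form
$$c\operatorname{Cap}_\beta(A)\le \mathbb P\{X(I)\cap A\ne\emptyset\}\le C\mathcal H^\beta(A),$$
where $\mathcal H^\beta$ is Hausdorff measure [BLX, DKN1]. Points in the critical dimension, and certain other critical sets, are known to be polar [MT, DMX1, LSXY]. The general characterization of polar sets beyond the Brownian sheet is described as unresolved in the 2026 paper [HLX].

**Nonlinear heat equations.** The bounds in [DKN2] lose an arbitrarily small amount in the index. Dalang and Pu [DP] obtained the lower bound $c\operatorname{Cap}_{d-6}(A)$ for smooth coefficients. Dalang, D. Nualart and Pu [DNP] obtained the upper bound $C\mathcal H^{d-6}(A)$ for independent components, $\sigma\in C_b^3$ and no drift. For $d=6$, almost all points are polar [DMX2]. The preprint [LX] announces polarity of all points and a sufficient condition for polarity of sets.

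### New results

Let $W$ be an $\mathbb R^{d'}$-valued white noise. We treat the first coordinate as time, and assume that $W$ is a white noise relative to a filtration $(\mathcal F_\tau)$ satisfying the usual conditions. A *solution* is any continuous field that satisfies the integral form of the equation, in the sense of [W], with $X_t$ being $\mathcal F_{t_1}$-measurable. Uniqueness is not needed. For Lipschitz coefficients this includes the usual strong solution.

**Assumption (A).** The $d\times d'$ matrix $\sigma(\zeta,z)$ is Borel, and for some $\Lambda\ge1$ and $\gamma\in(0,1]$,
$$\Lambda^{-1}\mathrm{Id}\le\sigma\sigma^\top\le\Lambda\,\mathrm{Id},\qquad |\sigma(\zeta,z)-\sigma(\zeta,z')|\le\Lambda|z-z'|^\gamma .$$
The drift $b$ is any bounded predictable $\mathbb R^d$-valued field, for instance a bounded Borel function of the solution.

**Theorem 1 (hyperbolic systems).** *Assume (A). Let $N\ge1$ and let $X$ solve*
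$$X_t=x_0+\int_{[0,t]}\sigma(\zeta,X_\zeta)\,W(d\zeta)+\int_{[0,t]}b(\zeta)\,d\zeta,\qquad t\in\mathbb R_+^N .$$
*Then $X$ satisfies $(\mathrm H_{d-2N})$ on every box in $(0,\infty)^N$.*

**Theorem 2 (heat systems).** *Assume (A). Let $D=[0,1]$ with homogeneous Dirichlet or Neumann conditions, or let $D=\mathbb R$ and $b=0$. Let $u$ be a mild solution on $(0,\infty)\times D$ of*
$$\partial_\tau u=\partial_x^2u+\sigma((\tau,x),u)\dot W+b,$$
*with bounded deterministic initial data. Then $u$ satisfies $(\mathrm H_{d-6})$ on every box in $(0,\infty)\times\operatorname{int}D$. For fixed $x\in\operatorname{int}D$, the process $u(\cdot,x)$ satisfies $(\mathrm H_{d-4})$ on every box in $(0,\infty)$.*

**Theorem 3 (fractional fields).** *Fractional Brownian motion from $\mathbb R^N$ to $\mathbb R^d$ of index $H\in(0,1)$ satisfies $(\mathrm H_{d-N/H})$ on every box in $\mathbb R^N\setminus\{0\}$. The fractional Brownian sheet with indices $H_1,\dots,H_N\in(0,1)$ satisfies $(\mathrm H_{d-\sum_i1/H_i})$ on every box in $(0,\infty)^N$.*

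Theorem 1 removes the $\varepsilon$-loss, the smoothness assumption and the restriction $N=2$ from [DN]. Theorems 2 and 3 replace Hausdorff measure by capacity. This is a strict improvement: for $\beta\ge0$, every compact set of finite $\mathcal H^\beta$-measure has zero capacity, and so do some of infinite measure.

In all three theorems, **a compact set is polar if and only if its capacity is zero**. When the index is $0$, a ball of radius $\varepsilon$ about a fixed point is hit with probability of order $1/\log(1/\varepsilon)$.

### Method and credit

As in classical potential theory (see [BPP]), we stop at the first hit and bound the subsequent occupation time from below. We use the dyadic form of energy, as in [PP]. Without the Markov property, a scale contributes to this lower bound only if the oscillation of the field at that scale is moderate. The first new ingredient shows that such scales carry most of the equilibrium potential at *every* hit, outside an event whose probability is of the order of the capacity (Section 2). Scales of small oscillation were used in a different way by Talagrand [T].

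The second new ingredient is a density estimate for rough coefficients (Section 3). It iterates, across scales, the freezing of coefficients used in [FP].

Throughout, $|B|$ is Lebesgue measure and $\#S$ is cardinality. Constants $c,C$ may change from line to line.

## 2. A hitting criterion with a one-parameter filtration

Fix $H_1,\dots,H_N\in(0,1)$ and put
$$\rho(s,t)=\max_i|s_i-t_i|^{H_i},\qquad Q=\sum_i1/H_i,\qquad\beta=d-Q .$$
Let $I,J$ be boxes with $I\subset\operatorname{int}J$. Let $(X_t)_{t\in J}$ be continuous, with $X_t$ being $\mathcal F_{t_1}$-measurable. Define
$$V_r(t)=\{s:\rho(s,t)\le r,\ s_1>t_1+(r/2)^{1/H_1}\}.$$
Then $|V_r(t)|=cr^Q$, the sets $V_{2^{-k}}(t)$ are disjoint for distinct $k$, and $V_r(t)\subset J$ for $t\in I$ and small $r$. Consider three conditions.

**(U)** There is $C$ with the following property. Let $S\subset\{0,1,\dots\}$ be finite, possibly empty. For $k\in S$, let $u_k,v_k\in J$ satisfy $\rho(u_k,v_k)\le2^{-k}$, and let $e_k\in\mathbb R^d$ be a unit vector. Put $\Theta=\sum_{k\in S}2^ke_k\cdot(X_{u_k}-X_{v_k})$. Then, for all $t\in J$ and Borel $B$,
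$$\mathbb E[e^\Theta;X_t\in B]\le C^{1+\#S}|B|.$$

**(L)** For every $K\ge1$ there are $c,r_0>0$ such that, for $t\in I$, $r\le r_0$, $s\in V_r(t)$ and Borel $f\ge0$,
$$\mathbb E[f(X_s)\mid\mathcal F_{t_1}]\ge cr^{-d}\int_{|z-X_t|\le Kr}f(z)\,dz$$
almost surely on the event $\{\mathbb P(|X_s-X_t|\le Kr\mid\mathcal F_{t_1})\ge1/4\}$.

**(P)** For distinct $s,t\in I$, the vectors $X_t$ and $(X_t,X_s)$ have densities $p_t$ and $p_{t,s}$. For every $M$ there are $c,C>0$, independent of $s,t$, such that for almost all $|x|,|y|\le M$,
$$p_t(x)\ge c,\qquad p_{t,s}(x,y)\le C(\rho(s,t)+|x-y|)^{-d}.$$

**Theorem 4.** *Conditions (U) and (L) imply the upper bound in $(\mathrm H_\beta)$, with a constant independent of $M$. Condition (P) implies the lower bound.*

### 2.1. Large oscillation at many scales is rare

Let $\mathcal Q_k$ be the family of half-open dyadic cubes of side $2^{-k}$ in $\mathbb R^d$, and let $q_k(x)\in\mathcal Q_k$ be the cube containing $x$. Put
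$$\Phi_k(t)=2^k\sup\{|X_s-X_t|:s\in J,\ \rho(s,t)\le2^{-k}\}.$$

**Lemma 5.** *Assume (U). There are $K_0,C$ such that, for every nonempty finite $S\subset\{1,2,\dots\}$ with $n=\max S$, and every $q\in\mathcal Q_n$,*
$$\mathbb P\Big\{\exists t\in I:\ X_t\in q,\ \sum_{k\in S}\Phi_k(t)>K_0\#S\Big\}\le C2^{-n\beta}e^{-\#S}.$$

*Proof.* Put $\lambda=1/(2\sqrt d)$. We first show that, for fixed $t\in J$ and nonempty finite $S\subset\{0,1,\dots\}$,
$$\mathbb E\Big[\exp\Big(\lambda\sum_{k\in S}\Phi_k(t)\Big);X_t\in B\Big]\le C^{\#S}|B|.\tag{1}$$

Choose $2^{-k-i}$-nets $\mathcal N_{k,i}$ of $\{s\in J:\rho(s,t)\le2^{-k}\}$, with $\mathcal N_{k,0}=\{t\}$ and $\#\mathcal N_{k,i}\le C2^{iQ}$. Give each $u\in\mathcal N_{k,i+1}$ a parent $u'\in\mathcal N_{k,i}$ within distance $2^{-k-i}$. Set
$$\Theta_i=\sum_{k\in S}\ \max_{u\in\mathcal N_{k,i+1},\,e}2^{k+i}e\cdot(X_u-X_{u'})\ \ge 0,$$
where $e$ ranges over the $2d$ signed coordinate vectors. This is a maximum of at most $C^{(i+1)\#S}$ sums of the type in (U), with index set $S+i$. Hence
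$$\mathbb E[e^{\Theta_i};X_t\in B]\le C^{(i+1)\#S}|B|.$$
By chaining and continuity, $\lambda\sum_{k\in S}\Phi_k(t)\le\sum_{i\ge0}2^{-i-1}\Theta_i$. Hölder's inequality with weights $2^{-i-1}$ gives (1).

Now take $S,n,q$ as in the lemma. Cover $I$ by $C2^{nQ}$ $\rho$-balls of radius $2^{-n}$ centred in $I$. For a centre $t^*$, put $\Psi=\sum_{k\in S}\Phi_{k-1}(t^*)$. For $t\in I$ in the corresponding ball, the triangle inequality gives
$$\Phi_k(t)\le4\Phi_{k-1}(t^*)\quad(k\in S),\qquad|X_t-X_{t^*}|\le2^{1-n}\Psi.$$
If such a $t$ realizes the event in the lemma, then $\Psi>K_0\#S/4$ and $\operatorname{dist}(X_{t^*},q)\le2^{1-n}\Psi$. Split according to $l\le\Psi<l+1$ and apply (1) with index set $S-1$. The probability for this ball is at most
$$\sum_{l\ge\lfloor K_0\#S/4\rfloor}C^{\#S}e^{-\lambda l}(4l+5)^d2^{-nd}\le C'2^{-nd}\big(Ce^{-\lambda K_0/8}\big)^{\#S}.$$
Choose $K_0$ large and sum over the balls. ∎

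### 2.2. The upper bound

If $\beta<0$ there is nothing to prove. Assume $\beta\ge0$, fix a nonempty compact set $A$, and put $p=\mathbb P\{X(I)\cap A\neq\emptyset\}$. For $n\ge1$, let $A_n$ be the union of the cubes of $\mathcal Q_n$ within distance $2^{-n}$ of $A$. No constant below depends on $A$ or $n$.

**Step 1: a discrete equilibrium measure.** Consider the probability measures on $A_n$ whose density is constant on each cube of $\mathcal Q_n$. They form a finite-dimensional simplex. Let $\nu_n$ minimize
$$\mathcal E_n(\nu)=\sum_{k=1}^n2^{k\beta}\sum_{q\in\mathcal Q_k}\nu(q)^2$$
over this simplex. Put
$$m=1/\mathcal E_n(\nu_n),\qquad\mu=m\nu_n,\qquad w_k(x)=2^{k\beta}\mu(q_k(x)).$$
The first-order conditions give $\sum_{k=1}^nw_k\ge1$ on $A_n$, with equality on the cubes of $\mathcal Q_n$ charged by $\mu$. For $x\in A_n$, take the largest $k\le n$ with $\mu(q_k(x))>0$, and a point $y\in q_k(x)$ lying in a charged cube of $\mathcal Q_n$. Then $w_l(x)\le w_l(y)$ for every $l\le n$. Therefore
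$$\sum_{k=1}^nw_k(x)=1\qquad(x\in A_n).\tag{2}$$
We will prove that $p\le Cm$.

**Step 2: an exceptional event.** Say that $q\in\mathcal Q_k$, with $1\le k\le n$, has *class* $j\ge0$ if
$$2^{-j-1}<2^{k\beta}\mu(q)\le2^{-j}.$$
For such a cube, let $S(q)$ be the set of levels $l\in\{1,\dots,k\}$ at which the cube containing $q$ also has class $j$. Thus $\max S(q)=k$. Let $\mathcal B(q)$ be the event in Lemma 5 for $S(q)$ and $q$. That lemma gives
$$\mathbb P(\mathcal B(q))\le C2^{j}\mu(q)e^{-\#S(q)}.$$

Let $\mathcal B$ be the union of the events $\mathcal B(q)$ over all $j\ge0$ and all cubes of class $j$ with $\#S(q)\ge2^{j/2}/32$. Distinct cubes with the same class and the same value of $\#S(q)$ cannot be nested, so they are disjoint. Consequently
$$\mathbb P(\mathcal B)\le Cm\sum_{j\ge0}2^j\sum_{l\ge2^{j/2}/32}e^{-l}\le Cm.\tag{3}$$

**Step 3: most of the potential comes from moderate scales.** Put $K=\max(16K_0,\sqrt d)$. We claim that, outside $\mathcal B$,
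$$\sum_{k=1}^nw_k(X_t)\mathbf 1\{\Phi_k(t)\le K\}\ge\tfrac34\quad\text{for every }t\in I\text{ with }X_t\in A_n.\tag{4}$$
Put $x=X_t$, and let $S_j$ be the set of $k\in\{1,\dots,n\}$ for which $q_k(x)$ has class $j$. The classes with $\#S_j<2^{j/2}/32$ have total weight at most $\frac1{32}\sum_j2^{-j/2}<\frac18$.

For any other class, $S_j=S(q)$ with $q=q_{\max S_j}(x)$. Since $\mathcal B(q)$ does not occur, $\sum_{k\in S_j}\Phi_k(t)\le K_0\#S_j$. So at most $\#S_j/16$ of these levels have $\Phi_k(t)>K$. Weights within a class differ by a factor of at most $2$, so those levels carry at most $1/8$ of the weight of the class. With (2), this proves (4).

**Step 4: occupation after the first hit.** Let $F\subset I$ be finite, and list its points so that the first coordinate is nondecreasing. Let $E_t$ be the event that $t$ is the first listed point with $X_t\in A_n$. Then $E_t\in\mathcal F_{t_1}$. Put $E=\bigcup_{t\in F}E_t$.

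Let $f$ be the density of $\mu$, and put $\pi_k(t)=\mathbb P(\Phi_k(t)\le K\mid\mathcal F_{t_1})$. Choose $k_0\ge1$ with $2^{-k_0}\le r_0$, where $r_0$ comes from (L). The ball of radius $K2^{-k}$ about $X_t$ contains $q_k(X_t)$. So, for $k_0\le k\le n$, condition (L) gives
$$\begin{aligned}\mathbb E\Big[\mathbf 1_{E_t}\int_{V_{2^{-k}}(t)}f(X_s)\,ds\Big]&\ge c\,\mathbb E\big[\mathbf 1_{E_t}w_k(X_t)\mathbf 1\{\pi_k(t)\ge\tfrac14\}\big]\\&\ge c\,\mathbb E\big[\mathbf 1_{E_t}w_k(X_t)\big(\mathbf 1\{\Phi_k(t)\le K\}-\tfrac14\big)\big].\end{aligned}$$
The second line uses $\mathbf 1\{\pi\ge\frac14\}\ge\pi-\frac14$ and the $\mathcal F_{t_1}$-measurability of $\mathbf 1_{E_t}w_k(X_t)$.

Sum over $k$ and $t$. The left side is at most $\mathbb E\int_Jf(X_s)\,ds\le Cm$, by (U) with $S=\emptyset$. The omitted levels $k<k_0$ have total weight at most $Cm$. By (2) and (4),
$$\tfrac34\mathbb P(E\setminus\mathcal B)-\tfrac14\mathbb P(E)\le Cm.$$
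Together with (3), this gives $\mathbb P(E)\le Cm$. Let $F$ increase to a dense subset of $I$. Since $X$ is continuous and $A_n$ contains a neighbourhood of $A$, we obtain $p\le Cm$.

**Step 5: passage to the limit.** Suppose $p>0$. We have shown that $\mathcal E_n(\nu_n)\le C/p$ for all $n$. Along a subsequence, $\nu_n$ converges weakly to a probability measure $\nu$ on $A$. Points at distance less than $2^{-k}$ lie in equal or adjacent cubes of $\mathcal Q_k$. Hence, along this subsequence,
$$(\nu\otimes\nu)\{|x-y|<2^{-k}\}\le3^d\liminf_n\sum_{q\in\mathcal Q_k}\nu_n(q)^2.$$
Also $\kappa_\beta(z)\le C+C\sum_{k\ge1}2^{k\beta}\mathbf 1\{|z|<2^{-k}\}$. By Fatou's lemma, the $\kappa_\beta$-energy of $\nu$ is at most $C/p$. Thus $p\le C\operatorname{Cap}_\beta(A)$. ∎

### 2.3. The lower bound

This is the standard second-moment argument, as in [KS, DN]. Splitting into dyadic ranges of $\rho(s,t)$ gives, for bounded $z$,
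$$\iint_{I^2}(\rho(s,t)+|z|)^{-d}\,ds\,dt\le C\sum_{k\ge0}2^{-kQ}(2^{-k}+|z|)^{-d}\le C\kappa_\beta(z).$$
Let $\chi_\varepsilon$ be the uniform density on the ball of radius $\varepsilon\le1$ about $0$. Since $\beta<d$, considering $|z|>4\varepsilon$ and $|z|\le4\varepsilon$ separately shows that $\kappa_\beta*\chi_\varepsilon*\chi_\varepsilon\le C\kappa_\beta$.

Let $\nu$ be a probability measure on $A$ with finite energy $\mathcal E$, and put $L=\int_I(\nu*\chi_\varepsilon)(X_t)\,dt$. Condition (P), used with $M+1$, gives $\mathbb EL\ge c$ and $\mathbb EL^2\le C\mathcal E$. So $X(I)$ comes within $\varepsilon$ of $A$ with probability at least $c/\mathcal E$. Let $\varepsilon\downarrow0$ and optimize over $\nu$. ∎

## 3. A density estimate for rough integrands

Let $D$ be a Borel subset of a Euclidean space with Lebesgue measure, or a single point with unit mass. We write $\zeta$ for a point of $[0,T]\times D$ and $\|\cdot\|$ for the $L^2$ norm on this space. Put $g^{>\tau}=g\mathbf 1\{\zeta_1>\tau\}$ and $g^{\le\tau}=g-g^{>\tau}$.

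In this section and the next, $\sigma(\zeta)$ and $b(\zeta)$ are predictable random fields, and $a=\sigma\sigma^\top$. We assume the following for some $\Lambda\ge1$ and $\theta\in(0,1]$.

**(C1)** $\Lambda^{-1}\mathrm{Id}\le a\le\Lambda\,\mathrm{Id}$, and $\int_D|b(\tau,y)|^2dy\le\Lambda$ for all $\tau$.

**(C2)** For each $\tau$ there is an $\mathcal F_\tau\otimes$Borel-measurable field $\sigma^\tau$ that equals $\sigma$ on $\{\zeta_1\le\tau\}$. The matrix $a^\tau=\sigma^\tau(\sigma^\tau)^\top$ obeys the bounds in (C1), and
$$\mathbb E\big[|\sigma^{\tau'}(\zeta)-\sigma^\tau(\zeta)|^2\mid\mathcal F_\tau\big]\le\Lambda(\tau'-\tau)^\theta\qquad\text{for all }\zeta\text{ and }\tau<\tau'.$$

For deterministic $g\in L^2$, define $\mathcal I(g)=\int g\sigma\,dW+\int gb\,d\zeta\in\mathbb R^d$. By (C1),
$$\mathbb E\big[|\mathcal I(g^{>\tau})|^2\mid\mathcal F_\tau\big]\le C_1\|g^{>\tau}\|^2,\qquad C_1=2\Lambda(d+T).\tag{5}$$
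For deterministic $\mathbb R^d$-valued $h\in L^2$, put
$$M^h=\int(\sigma^\top h)\cdot dW,\qquad \frac{d\mathbb P^h}{d\mathbb P}=\exp\big(M^h-\tfrac12\|\sigma^\top h\|^2\big).$$
Since $\|\sigma^\top h\|^2\le\Lambda\|h\|^2$, Girsanov's theorem shows that $d\widetilde W=dW-\sigma^\top h\,d\zeta$ is a white noise under $\mathbb P^h$.

**Proposition 6.** *Let $\ell\in\{1,2\}$ and $0\le\tau_0<T_1\le T_\ell\le T$. Let $g=(g_1,\dots,g_\ell)^\top$ be deterministic, with $g_i\in L^2$ vanishing unless $\tau_0<\zeta_1\le T_i$. Let $\Gamma(\tau)$ be the Gram matrix of the functions $g_i^{>\tau}$. Suppose that, for some $c_0,\alpha>0$:*

1. *$c_0\mathrm{Id}\le\Gamma(\tau_0)\le c_0^{-1}\mathrm{Id}$;*
2. *$\det\Gamma(\tau)\ge c_0(T_1-\tau)^\alpha$ for $\tau_0\le\tau\le T_1$;*
3. *if $\ell=2$, then $\|g_2^{>\tau}\|^2\ge c_0(T_2-\tau)^\alpha$ for $T_1\le\tau\le T_2$.*

*Put $Z=\mathcal I(g)=(\mathcal I(g_i))_{i\le\ell}\in\mathbb R^{\ell d}$. The following hold with constants depending only on $d,d',T,\Lambda,\theta,c_0,\alpha$.*

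*(a) Under $\mathbb P^h$, the vector $Z$ has a density bounded by $Ce^{C\|h\|^2}(1+|z|)^{-d}$.*

*(b) Under $\mathbb P$, the vector $Z$ has a conditional density given $\mathcal F_{\tau_0}$, and it is at least $ce^{-C|z|^2}-C(T_\ell-\tau_0)^{\theta/8}$.*

*Proof.* Fix $\varepsilon\in(0,1]$. No constant will depend on $\varepsilon$.

**Step 1: a partition of time.** The matrix $\Gamma_\varepsilon(\tau)=\Gamma(\tau)+\varepsilon\mathrm{Id}$ is continuous and nonincreasing in $\tau$. Let $\tau_{j+1}$ be the largest $\tau\le T_\ell$ with
$$\det\Gamma_\varepsilon(\tau)\ge\tfrac12\det\Gamma_\varepsilon(\tau_j).$$
The determinant halves at every step except possibly the last, so we reach $\tau_n=T_\ell$ in finitely many steps. Write $\Gamma_j=\Gamma_\varepsilon(\tau_j)$ and $\Delta_j=\tau_{j+1}-\tau_j$. The eigenvalues of $\Gamma_j^{-1/2}\Gamma_{j+1}\Gamma_j^{-1/2}$ are at most $1$ and have product at least $1/2$. Hence
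$$\tfrac12\Gamma_j\le\Gamma_{j+1}\le\Gamma_j.\tag{6}$$

Let $0<\delta\le T$. By assumptions 1 and 2, at most $C\log(2T/\delta)$ steps lie in $[\tau_0,T_1-\delta]$. If $\ell=2$, the determinant on $[T_1,T_2]$ equals $\varepsilon(\varepsilon+\|g_2^{>\tau}\|^2)$, so assumption 3 gives the same bound on $[T_1,T_2-\delta]$. Every other step meets one of the intervals $(T_i-\delta,T_i)$, and at most four of these steps are longer than $\delta$. Thus $\#\{j:\Delta_j>\delta\}\le C\log(2T/\delta)$. It follows that
$$\sum_j\Delta_j^\eta\le C_\eta\qquad\text{for every }\eta>0.\tag{7}$$

**Step 2: Gaussian approximations.** Define the $\mathcal F_{\tau_j}$-measurable quantities
$$Y_j=\mathcal I(g^{\le\tau_j})+\int_{\zeta_1>\tau_j}g\otimes a^{\tau_j}h\,d\zeta,\qquad\Sigma_j=\int_{\zeta_1>\tau_j}gg^\top\otimes a^{\tau_j}d\zeta+\varepsilon\mathrm{Id}.$$
Then $Y_n=Z$ and $\Sigma_n=\varepsilon\mathrm{Id}$. Let $D_j=(\tau_j,\tau_{j+1}]\times D$. Since $a^{\tau_{j+1}}=a$ on $D_j$, we have $Y_{j+1}-Y_j=\xi_j+R_j$, where
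$$\xi_j=\int_{D_j}g\otimes\sigma^{\tau_j}d\widetilde W,$$
$$R_j=\int_{D_j}g\otimes(\sigma^{\tau_{j+1}}-\sigma^{\tau_j})\,d\widetilde W+\int_{D_j}g\otimes b\,d\zeta+\int_{\zeta_1>\tau_j}g\otimes(a^{\tau_{j+1}}-a^{\tau_j})h\,d\zeta .$$
Put also
$$\Sigma_j'=\int_{\zeta_1>\tau_{j+1}}gg^\top\otimes a^{\tau_j}d\zeta+\varepsilon\mathrm{Id}.$$

Write $\mathbb E_j=\mathbb E^h[\,\cdot\mid\mathcal F_{\tau_j}]$, and let $\phi_\Sigma$ be the centred Gaussian density with covariance $\Sigma$. Under $\mathbb P^h$, given $\mathcal F_{\tau_j}$, the vector $\xi_j$ is centred Gaussian with covariance $\Sigma_j-\Sigma_j'$. Therefore
$$\mathbb E_j\,\phi_{\Sigma_j'}(z-Y_j-\xi_j)=\phi_{\Sigma_j}(z-Y_j).\tag{8}$$

**Step 3: the error in one step.** Fix $j$ and put $B_j=\Gamma_j^{1/2}\otimes\mathrm{Id}_d$. A hat denotes normalization by $B_j$: for vectors $\hat v=B_j^{-1}v$, and for matrices $\hat\Sigma=B_j^{-1}\Sigma B_j^{-1}$. In the integrals above this replaces $g$ by $\Gamma_j^{-1/2}g$, whose squared norm on $\{\zeta_1>\tau_j\}$ is at most $\ell$. By (6), the matrices $\hat\Sigma_j,\hat\Sigma_j',\hat\Sigma_{j+1}$ lie between $(2\Lambda)^{-1}\mathrm{Id}$ and $\Lambda\,\mathrm{Id}$.

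Put $h_j=\|h\mathbf 1_{D_j}\|$. The Girsanov factor over $D_j$ has $\mathbb P$-conditional second moment at most $e^{\Lambda h_j^2}$. Bayes' formula, Cauchy–Schwarz, (C2) and the boundedness of the fields $\sigma^\tau$ give
$$\mathbb E_j|\sigma^{\tau_{j+1}}(\zeta)-\sigma^{\tau_j}(\zeta)|^2\le Ce^{\Lambda h_j^2}\Delta_j^{\theta/2}.$$
The same bound holds for $a^{\tau_{j+1}}-a^{\tau_j}$. Also $\|b\mathbf 1_{D_j}\|^2\le\Lambda\Delta_j$. The Itô isometry and Cauchy–Schwarz now give
$$\mathbb E_j\big(|\hat R_j|+|\hat\Sigma_{j+1}-\hat\Sigma_j'|\big)^2\le C(1+\|h\|)^2e^{\Lambda h_j^2}\Delta_j^{\theta/2}.\tag{9}$$
Put $p=3d+1$. By Burkholder's inequality and the boundedness of the fields $\sigma^\tau$,
$$\mathbb E_j(1+|\hat\xi_j|+|\hat R_j|)^{2p}\le C(1+\|h\|)^{2p}.\tag{10}$$

Let $\psi(x)=(1+|x|)^{-p}$. For $(2\Lambda)^{-1}\mathrm{Id}\le\Sigma\le\Lambda\,\mathrm{Id}$, the first derivatives of $\phi_\Sigma(x)$ in $x$ and in $\Sigma$ are bounded by $C\psi(x)$. Moreover $\psi(x-v)\le(1+|v|)^p\psi(x)$. For $\Sigma,\Sigma'$ in this range, the mean value theorem gives
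$$|\phi_\Sigma(x-\xi-R)-\phi_{\Sigma'}(x-\xi)|\le C(|R|+|\Sigma-\Sigma'|)(1+|\xi|+|R|)^p\psi(x).$$
In the same range, $\psi\le C\,\psi*\phi_\Sigma$, because $\phi_\Sigma\ge c$ on the unit ball.

Combine these two facts with (8)–(10) and undo the normalization. With
$$\psi_j(z)=\frac{\psi(B_j^{-1}z)}{\det B_j},\qquad\omega_j=(1+\|h\|)^{p+1}e^{\Lambda h_j^2}\Delta_j^{\theta/4},$$
we obtain
$$\big|\mathbb E_j\phi_{\Sigma_{j+1}}(z-Y_{j+1})-\phi_{\Sigma_j}(z-Y_j)\big|\le C\omega_j\,(\psi_j*\phi_{\Sigma_j})(z-Y_j).\tag{11}$$

**Step 4: iteration.** Put $f_j(z)=\mathbb E_0\,\phi_{\Sigma_j}(z-Y_j)$. We compute this from a regular conditional law, so that it is continuous in $z$. Since $\psi_j$ is deterministic, (11) gives
$$|f_{j+1}-f_j|\le C\omega_j\,\psi_j*f_j.$$
Let $\|f\|_*=\sup_z(1+|z|)^d|f(z)|$. As $B_j\le C\,\mathrm{Id}$ and $p>d+\ell d$, we have $\int(1+|z|)^d\psi_j(z)\,dz\le C$. Hence
$$\|f_{j+1}-f_j\|_*\le C\omega_j\|f_j\|_*.\tag{12}$$

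Assumption 1 and $|Y_0|\le C\|h\|$ give $\|f_0\|_*\le C(1+\|h\|)^d$. The inequality $\log(1+x)\le Cx^{1/(p+1)}$ gives
$$\log(1+C\omega_j)\le\Lambda h_j^2+C(1+\|h\|)\Delta_j^{\theta/(4p+4)}.$$
By (7), these logarithms sum to at most $C(1+\|h\|^2)$. Therefore $\|f_j\|_*\le Ce^{C\|h\|^2}$ for all $j$.

The function $f_n$ is the conditional law of $Z$ convolved with $\phi_{\varepsilon\mathrm{Id}}$. Letting $\varepsilon\downarrow0$ along a sequence proves (a), even conditionally on $\mathcal F_{\tau_0}$.

If $h=0$, then $f_0=\phi_{\Sigma_0}\ge ce^{-C|z|^2}$. By (12) and (7),
$$\|f_n-f_0\|_\infty\le C\sum_j\Delta_j^{\theta/4}\le C(T_\ell-\tau_0)^{\theta/8}.$$
Letting $\varepsilon\downarrow0$ proves (b). ∎

## 4. Fields given by stochastic integrals

Keep (C1) and (C2), and let $J\subset\{0<t_1\le T\}$. Consider a continuous field
$$X_t=x_0(t)+\mathcal I(G_t),\qquad t\in J.$$
Here $x_0$ is deterministic and $\rho$-Lipschitz, and $G_t\in L^2$ is deterministic and vanishes for $\zeta_1>t_1$. Write $X_t^\tau=x_0(t)+\mathcal I(G_t^{\le\tau})$. Assume the following, uniformly over points of $J$.

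**(K1)** $\|G_t^{>\tau}\|\asymp(t_1-\tau)^{H_1}$ for $0\le\tau\le t_1$.

**(K2)** For some $\alpha>0$, the Gram determinant of $G_s^{>\tau}$ and $G_t^{>\tau}$ is at least $c\rho(s,t)^2(t_1-\tau)^\alpha$ whenever $0\le\tau\le t_1\le s_1$.

**(K3)** If $S\subset\{0,1,\dots\}$ is finite and $\rho(u_k,v_k)\le2^{-k}$, then the functions $\gamma_k=2^k(G_{u_k}-G_{v_k})$ satisfy
$$\Big\|\sum_{k\in S}\lambda_k\gamma_k\Big\|^2\le C\sum_{k\in S}\lambda_k^2\qquad\text{for all real }\lambda_k.$$

We may assume $\alpha\ge2H_1$. Conditions (K1) and (K3) imply $\|G_s-G_t\|\le C\rho(s,t)$.

**Theorem 7.** *Under these assumptions, $X$ satisfies (U), (L) and (P), and hence $(\mathrm H_{d-Q})$ on $I$.*

*Proof.* **Condition (U).** Put $h=\sum_{k\in S}\gamma_ke_k$. By (K3), applied to each coordinate, $\|h\|^2\le C\#S$. The contributions of $x_0$ and $b$ to $\Theta$ are at most $C\#S$. Hence
$$e^\Theta\le e^{C\#S}e^{M^h}\le e^{C'\#S}\,\frac{d\mathbb P^h}{d\mathbb P}.$$
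Now apply Proposition 6(a) with $\ell=1$, $g=G_t$, $\tau_0=0$ and $T_1=t_1$.

**Condition (L).** Apply Proposition 6(b) to $g=G_s^{>\tau}/\|G_s^{>\tau}\|$, with $\tau_0=\tau$ and $T_1=s_1$. By (K1), its hypotheses hold uniformly, and its error term tends to zero with $\|G_s^{>\tau}\|$. So for every $K'$ there are $c,r_1>0$ with the following property.

$(*)$ *If $0<r':=\|G_s^{>\tau}\|\le r_1$, then the conditional density of $X_s$ given $\mathcal F_\tau$ is at least $c(r')^{-d}$ on the ball of radius $K'r'$ about $X_s^\tau$.*

For $s\in V_r(t)$ and $\tau=t_1$, we have $r'\asymp r$. By (5) and Chebyshev's inequality, $|X_s-X_s^\tau|\le Cr$ with conditional probability at least $7/8$. On the event in (L), this forces $|X_s^\tau-X_t|\le(K+C)r$. So $(*)$, with $K'$ large, gives (L).

**The two-point bound in (P).** By symmetry assume $t_1\le s_1$. Take
$$g_1=G_t,\qquad g_2=\frac{G_s-G_t}{\rho(s,t)},\qquad\tau_0=0,\quad T_1=t_1,\quad T_2=s_1.$$
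Both functions have bounded norm, so (K2) gives assumptions 1 and 2 of Proposition 6. For $\tau\ge t_1$ we have $g_2^{>\tau}=G_s^{>\tau}/\rho(s,t)$, so (K1) gives assumption 3. Apply part (a) with $h=0$ and change variables. Since $|x_0(s)-x_0(t)|\le C\rho(s,t)$, this yields
$$p_{t,s}(x,y)\le C\rho(s,t)^{-d}\big(1+|x-y|/\rho(s,t)\big)^{-d}.$$

**The lower bound in (P).** Take $K'=2\sqrt{C_1}+1$ in $(*)$, and fix $0<r\le r_1$ with $2r^2<\inf_{t\in J}\|G_t\|^2$. Given $t$, choose $\tau'<\tau<t_1$ such that $G_t^{>\tau}$ and $g=G_t\mathbf 1\{\tau'<\zeta_1\le\tau\}$ both have norm $r$. By (5), there is $R$, independent of $t$, such that $\Omega_0=\{|X_t^{\tau'}|\le R\}$ has probability at least $1/2$.

For $|x|\le M$, define the predictable field
$$v=\mathbf 1_{\Omega_0}\,r^{-2}g\,\sigma^\top a^{-1}(x-X_t^{\tau'}).$$
It satisfies $\|v\|^2\le\Lambda(M+R)^2/r^2$. Let $\mathbb P'$ be the Girsanov measure under which $dW'=dW-v\,d\zeta$ is a white noise. It agrees with $\mathbb P$ on $\mathcal F_{\tau'}$. On $\Omega_0$,
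$$X_t^\tau=x+\int g\sigma\,dW'+\int gb\,d\zeta.$$
By (5) under $\mathbb P'$, the event $\{|X_t^\tau-x|\le2\sqrt{C_1}\,r\}$ has $\mathbb P'$-probability at least $1/4$. By Cauchy–Schwarz, its $\mathbb P$-probability is at least $\frac1{16}\exp(-\Lambda(M+R)^2/r^2)$.

Now $(*)$ gives $p_t\ge c$ almost everywhere on the ball of radius $r$ about $x$, uniformly in $t$ and $|x|\le M$. ∎

## 5. Proofs of the main theorems

### 5.1. The coefficients

Choose a box $J$ with $I\subset\operatorname{int}J$ inside the relevant open parameter domain, and take $T$ large. Both SPDEs have the form $X_\zeta=x_0(\zeta)+\mathcal I(G_\zeta)$ on $(0,T]\times D$, with $\sigma(\zeta)=\sigma(\zeta,X_\zeta)$.

- In Theorem 1, $D=[0,T]^{N-1}$, $G_t=\mathbf 1_{[0,t]}$, and every $H_i$ equals $1/2$.
- In Theorem 2, $G_t(\zeta)=\mathsf p_{t_1-\zeta_1}(t_2,\zeta_2)\mathbf 1\{\zeta_1<t_1\}$, where $\mathsf p$ is the heat kernel of $D$, and $(H_1,H_2)=(1/4,1/2)$.

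In both cases $x_0$ is smooth on $J$, and (C1) holds after enlarging $\Lambda$. Also, for all $\zeta$ and $\tau<\tau'$,
$$\|G_\zeta^{\le\tau'}-G_\zeta^{\le\tau}\|^2\le C(\tau'-\tau)^{1/2}.\tag{13}$$
For the heat kernel this follows from $\int_D\mathsf p_v(x,y)^2dy=\mathsf p_{2v}(x,x)\le Cv^{-1/2}$ for $v\le T$.

Set $\sigma^\tau(\zeta)=\sigma(\zeta,X_\zeta^\tau)$, using a jointly measurable version of $X^\tau$ that equals $X$ on $\{\zeta_1\le\tau\}$. By (A), Jensen's inequality, (5) and (13), condition (C2) holds with $\theta=\gamma/2$. By Theorem 7, it remains to check (K1)–(K3).

### 5.2. Proof of Theorem 1

Here $Q=2N$ and $\rho(s,t)^2=\max_i|s_i-t_i|$. Condition (K1) follows from $\|G_t^{>\tau}\|^2=(t_1-\tau)t_2\cdots t_N$.

For (K2), let $U$ and $V$ be the parts of $[0,s]$ and $[0,t]$ in $\{\zeta_1>\tau\}$. The Gram determinant is
$$|U||V|-|U\cap V|^2\ge|U\cap V|\,|U\triangle V|\ge c(t_1-\tau)^2\rho(s,t)^2.$$

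For (K3), the function $\gamma_k$ is bounded by $2^k$ and supported on a set of measure at most $C4^{-k}$. Hence $|\langle\gamma_k,\gamma_l\rangle|\le C2^{-|k-l|}$, which gives (K3). ∎

### 5.3. Proof of Theorem 2

**Conditions (K1) and (K2).** The upper bound in (K1) follows from (13). For the lower bounds we use Duhamel's formula: if $\varphi$ is smooth and compactly supported in $(0,\infty)\times\operatorname{int}D$, then
$$\langle G_t,(\partial_1-\partial_2^2)\varphi\rangle=\varphi(t).$$
Fix $\chi\in C_c^\infty((-1,1)^2)$ with $\chi(0)=1$, and take
$$\varphi(\zeta)=\chi\big((\zeta_1-s_1)/r^4,\ (\zeta_2-s_2)/r^2\big).$$
Here $r\le\min(r_*,(s_1-\tau)^{1/4})$, and $r_*>0$ is a constant that keeps the support away from $\partial D$. Then $\varphi$ is supported in $\{\zeta_1>\tau\}$, and $\|(\partial_1-\partial_2^2)\varphi\|\le C/r$. Cauchy–Schwarz gives $\|G_s^{>\tau}\|\ge cr$, which proves (K1).

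If in addition $r\le\rho(s,t)$, then $\varphi(t)=0$, so $\|G_s^{>\tau}-\lambda G_t^{>\tau}\|\ge cr$ for every real $\lambda$. We can take $r\ge c\rho(s,t)(s_1-\tau)^{1/4}$. The Gram determinant is therefore
$$\|G_t^{>\tau}\|^2\inf_\lambda\|G_s^{>\tau}-\lambda G_t^{>\tau}\|^2\ge c\rho(s,t)^2(t_1-\tau).$$

**Condition (K3).** We use a sufficient condition that will serve again below. Suppose there are mutually orthogonal projections $(P_j)_{j\in\mathbb Z}$, summing to the identity, and $\eta>0$, such that
$$\|P_j\gamma_k\|\le C2^{-\eta|j-k|}.\tag{14}$$
Then Young's convolution inequality gives (K3):
$$\Big\|\sum_k\lambda_k\gamma_k\Big\|^2\le C\sum_j\Big(\sum_k|\lambda_k|2^{-\eta|j-k|}\Big)^2\le C\sum_k\lambda_k^2.$$

Extend $G_t$ by the same formula to all $\zeta_1\in\mathbb R$. This can only increase the norm in (K3). Take the Fourier transform in time and the spectral transform in space. Up to a constant, $G_u-G_v$ becomes
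$$\frac{e^{-i\omega u_1}\mathsf e_\xi(u_2)-e^{-i\omega v_1}\mathsf e_\xi(v_2)}{\xi^2-i\omega}.$$
On the line, $\mathsf e_\xi(x)=e^{-i\xi x}$ and $\xi$ carries Lebesgue measure. On $[0,1]$, the $\mathsf e_\xi$ are the normalized sine or cosine eigenfunctions, and $\xi\in\{\pi,2\pi,\dots\}$ carries counting measure. The constant Neumann mode is treated below.

Let $P_j$ be restriction to the shell $2^j\le\max(|\omega|^{1/4},|\xi|^{1/2})<2^{j+1}$. This shell has measure at most $C2^{6j}$. On it the denominator has modulus at least $2^{4j}$. If $\rho(u,v)\le2^{-k}$, the numerator has modulus at most $C\min(1,4^{j-k})$. Thus
$$\|P_j\gamma_k\|\le C2^{k-j}\min(1,4^{j-k})=C2^{-|j-k|}.$$
The constant Neumann mode of $\gamma_k$ has norm $2^k|u_1-v_1|^{1/2}\le2^{-k}$, so we can include it in $P_0$. This proves (14).

Theorem 7 now applies with $Q=6$. Conditions (K1)–(K3) persist when the space coordinate is fixed. In that case $N=1$ and $Q=4$, which gives the second assertion. ∎

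### 5.4. Proof of Theorem 3

We verify the hypotheses of Theorem 4 directly. The coordinates of $X$ are independent copies of a centred real Gaussian field, which we denote by $G_t\in L^2(\mathbb P)$. For fractional Brownian motion take all $H_i=H$. Let $\mathcal F_\tau$ be generated by the $X_u$ with $u\in J$ and $u_1\le\tau$.

On $J$ we have $\operatorname{Var}G_t\asymp1$. We claim that (K3) holds in $L^2(\mathbb P)$, and that
$$\operatorname{Var}(G_s\mid\mathcal F_{t_1})\ge c(s_1-t_1)^{2H_1}\quad(s_1>t_1),\qquad\operatorname{Var}(G_s\mid G_t)\ge c\rho(s,t)^2.\tag{15}$$

**Fractional Brownian motion.** Pitt [P, Lemma 7.1] proved that
$$\operatorname{Var}(G_s\mid G_u:|u-s|\ge r)\ge cr^{2H}\qquad(0<r\le|s|).$$
This gives (15). For (K3), use the isometry $G_t\mapsto c(e^{it\cdot\xi}-1)|\xi|^{-H-N/2}$ into $L^2(\mathbb R^N)$. Let $P_j$ be restriction to $2^j\le|\xi|^H<2^{j+1}$. Then
$$\|P_j\gamma_k\|\le C2^{k-j}\min(1,2^{(j-k)/H}).$$
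This is (14) with $\eta=\min(1,1/H-1)$.

**The fractional Brownian sheet.** Identify $G_t$ isometrically with $B^1_{t_1}\otimes\dots\otimes B^N_{t_N}$, where $B^i$ is a one-parameter fractional Brownian motion of index $H_i$. On $J$, each factor has norm comparable to $1$.

For the first bound in (15), project the first factor onto the orthogonal complement of $\{B^1_v:0\le v\le t_1\}$. For the second, choose $i$ with $|s_i-t_i|^{H_i}=\rho(s,t)$, and project the $i$th factor onto the orthogonal complement of $B^i_{t_i}$. In each case the projection annihilates the conditioning variables, and Pitt's inequality gives the required lower bound.

For (K3), write $G_u-G_v$ as a sum of $N$ terms by changing one coordinate at a time. The $i$th term satisfies (14), with the one-parameter projections acting on the $i$th factor. The triangle inequality gives (K3). This proves the claim.

**Verification of (U), (L) and (P).** By (K3), $\operatorname{Var}\Theta\le C\#S$. Exponential tilting of a Gaussian vector changes only its mean. So
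$$\mathbb E[e^\Theta;X_t\in B]=e^{\operatorname{Var}\Theta/2}\,\mathbb P\{X_t+\mathbb E[\Theta X_t]\in B\}\le C^{1+\#S}|B|,$$
which is (U).

Let $s\in V_r(t)$. By (15) and the bound $\|G_s-G_t\|\le Cr$, the conditional law of $X_s$ given $\mathcal F_{t_1}$ is Gaussian with covariance comparable to $r^2\mathrm{Id}$. On the event in (L), Chebyshev's inequality puts its mean within $(K+C)r$ of $X_t$. This gives (L).

The lower bound in (P) is immediate. Given $X_t=x$, the vector $X_s$ is Gaussian with covariance comparable to $\rho(s,t)^2\mathrm{Id}$. Its mean is $\lambda x$, where
$$|\lambda-1|=\frac{|\langle G_s-G_t,G_t\rangle|}{\|G_t\|^2}\le C\rho(s,t).$$
This gives the two-point bound in (P) for $|x|\le M$. Theorem 4 completes the proof. ∎
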